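\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Hs}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Mat}{\mathbb M}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\,\overline{\otimes}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Lipschitz Kadison--Kastler stability}
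\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if two von Neumann algebras $M$ and $N$ are closer than an absolute constant in the Kadison--Kastler metric $d$, then $uMu^*=N$ for a unitary $u$ with $\|u-I\|\leq 15\,d(M,N)$. The linear rate is optimal. On the way we prove that every von Neumann algebra has property $D_k$ with $k=3+\sqrt2$.

Two natural strengthenings fail. The unitary cannot always be found in $(M\cup N)''$, and arbitrarily close separable exact $C^*$-algebras need not be isomorphic.
\end{abstract}

\maketitle

\section{Introduction}

The Kadison--Kastler distance $d(M,N)$ between two operator algebras on a Hilbert space is the Hausdorff distance between their unit balls \cite{KK}. Conjugation by a unitary $u$ moves an algebra by at most $2\|u-I\|$, and the strong Kadison--Kastler conjecture asks whether all small perturbations of a von Neumann algebra come from unitaries near $I$. The amenable case is due to Christensen, Johnson, and Raeburn and Taylor \cite{C1,C3,J,RT}. The first nonamenable examples were the factors $(L^\infty(X)\rtimes SL_n(\mathbb Z))\vt R$, $n\geq3$, for which Cameron, Christensen, Sinclair, Smith, White and Wiggins obtained $\|u-I\|\leq10^9\gamma$ when $d(M,N)<\gamma<10^{-9}$ \cite{CCSSWW}. A recent preprint of OpenAI \cite{OA1} proves the conjecture for all von Neumann algebras. Its main theorem gives a universal $\delta$ for each $\eps$, and does not assert a rate.

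Our main result gives the optimal rate, with a small constant.

\begin{main}\label{TA}
There is an absolute constant $\gamma_0>0$ with the following property. If $M,N\subseteq\B(\Hs)$ are von Neumann algebras containing $I$ and $d(M,N)<\gamma_0$, then there is a unitary $u$ on $\Hs$ with
\[
uMu^*=N\qquad\text{and}\qquad\|u-I\|\leq15\,d(M,N).
\]
\end{main}

Every unitary carrying $M$ onto $N$ has $\|u-I\|\geq d(M,N)/2$. So Theorem \ref{TA} determines the least value of $\|u-I\|$ to within a factor of $30$, for every close pair. We do not know the best constant, and we have not evaluated $\gamma_0$.

The constant $15$ rests on an estimate for commutators. We write $\ad(T)(x)=[T,x]$.

\begin{main}\label{TB}
Every von Neumann algebra $M\subseteq\B(\Hs)$ has property $D_{3+\sqrt2}$. That is,
\[
\dist(T,M')\leq(3+\sqrt2)\,\|\ad(T)|_M\|,\qquad T\in\B(\Hs).
\]
\end{main}

The existence of some such constant solves Kadison's similarity problem, by \cite{Ki}, and was first proved in \cite{OA2}; see also \cite{OA1}. The new point is its size. The corner estimate underlying \cite{OA2} has a constant above $10^5$.

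It is natural to ask for more than Theorem \ref{TA}. In the amenable case $u$ can be chosen in $(M\cup N)''$ \cite{C3}. For $C^*$-algebras, the conjecture recorded in \cite{CCSSWW} is that close separable algebras are isomorphic, or even spatially isomorphic. This holds for nuclear algebras \cite{CSSWW} and fails without separability \cite{CC}. The spatial version is disproved in \cite{OA3}, which leaves abstract isomorphism undecided. We answer both questions negatively.

\begin{main}\label{TC}
Let $\eps>0$. On a separable Hilbert space there exist:
\begin{enumerate}
\item\label{TC1} {\rm II}$_1$ factors $M,N$ with $d(M,N)<\eps$ such that no unitary of $(M\cup N)''$ conjugates $M$ onto $N$;
\item\label{TC2} a continuum of pairwise nonisomorphic unital separable exact $C^*$-algebras at mutual distances less than $\eps$.
\end{enumerate}
\end{main}

The strategy for Theorem \ref{TA} is Newton's method, as in \cite{J,RT}: we move $M$ by a unitary within $O(\gamma)$ of $I$ so that a distance $\gamma$ becomes $O(\gamma^2)$. Theorem \ref{TB} is proved in Section \ref{SCorner}. Section \ref{SNorm} uses Longo's simple subfactors to bound the size of a Newton step. Section \ref{SFin} constructs the step for a II$_1$ factor in standard position. There a determinant assigns a phase to each unitary of $M$, and a two-sided average shows that this phase is almost a quadratic form. Sections \ref{SIII} and \ref{SMain} reduce the general case to that one, and Section \ref{SEx} proves Theorem \ref{TC}.

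No result of \cite{OA1,OA2,OA3} is assumed, but several of our steps have precedents there. Small corners of free products are central to \cite{OA2}, and a word estimate like (\ref{word}) appears in \cite{OA1}. The plan of Section \ref{SIII} and the reductions of Section \ref{SMain} are also those of \cite{OA1}: compare the Tomita operators, use an infinitesimal estimate along a path, and pass to the core. Section \ref{SFin} takes a different route from the boundary argument of \cite{OA1}. Section \ref{SEx} builds on the deformation, sequence algebras and tensor norm test of \cite{OA3}; what we add is an invariant of abstract isomorphism.

\section{Preliminaries}\label{SPre}

Von Neumann algebras contain the identity of the underlying space. We write $M\subseteq_\gamma N$ if $\dist(x,N)\leq\gamma\|x\|$ for all $x\in M$. These distances are attained, by weak$^*$ compactness. We call $M$ and $N$ \emph{$\gamma$-close} if also $N\subseteq_\gamma M$. This holds with $\gamma=d(M,N)$.

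The symbol $O(t)$ denotes a scalar, vector or operator of norm at most $Ct$, where $C$ is an absolute constant. Statements containing $O(\gamma)$ are asserted for $\gamma$ below an absolute threshold. If $M\subseteq_\gamma N$, then contractions and unitaries of $M$ lie within $O(\gamma)$ of contractions and unitaries of $N$. An algebra close to a II$_1$ factor is a II$_1$ factor \cite{KK}.

\begin{lemma}\label{reverse}
If $M\subseteq_\delta N\subseteq_{1/8}M$ and $\delta\leq1/8$, then $N\subseteq_{2\delta}M$.
\end{lemma}

\begin{proof}
Let $s$ be least with $N\subseteq_sM$. For a contraction $y\in N$, take $x\in M$ with $\|x-y\|\leq1/8$ and $y_1\in N$ with $\|x-y_1\|\leq9\delta/8$. Then $\|y-y_1\|\leq1/3$, so $s\leq9\delta/8+s/3$.
\end{proof}

\begin{definition}\label{corr}
A \emph{correction} for a $\gamma$-close pair $(M,N)$ is a skew-adjoint operator $h=O(\gamma)$ such that
\begin{equation}\label{correq}
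\dist(x+[h,x],N)=O(\gamma^2),\qquad x\in M,\ \|x\|\leq1.
\end{equation}
\end{definition}

When we assert that corrections exist for a class of pairs, the implied constants are the same throughout the class. Equivalently, $u=e^h=I+O(\gamma)$ satisfies $uMu^*\subseteq_{O(\gamma^2)}N$. In looking for a correction we may therefore conjugate $N$ by a unitary $I+O(\gamma)$.

If $P$ is amenable, then the weak$^*$ closed convex hull of $\{uTu^*:u\in\U(P)\}$ meets $P'$. We call a point of the intersection an \emph{average of $T$ over $P$}. We also use Arveson's distance formula \cite{A,C2}:
\begin{equation}\label{arveson}
\dist(T,M')=\tfrac12\|\ad(T)|_M\|_\cb.
\end{equation}
A subalgebra $R\subseteq M$ is \emph{irreducible} if $R'\cap M=\C I$. The next theorem collects our main tools.

\begin{theorem}\label{tools}
\begin{enumerate}[\rm(i)]
\item\label{tC} {\rm(Christensen \cite{C3})} If $P$ is amenable and $P\subseteq_\gamma N$ with $\gamma<1/100$, then $vPv^*\subseteq N$ for a unitary $v=I+O(\gamma)$ in $(P\cup N)''$.
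\item\label{tP1} {\rm(Popa \cite{P1}; Sinclair--Smith \cite{SS2})} A finite von Neumann algebra $M$ with separable predual has an amenable subalgebra $P\supseteq\Z(M)$ with $P'\cap M=\Z(M)$.
\item\label{tP2} {\rm(Popa \cite{P2})} If $R$ is an irreducible subfactor of a {\rm II}$_1$ factor $M$ with separable predual, then $R^\omega$ contains a diffuse abelian subalgebra that is free from $M$ in the ultrapower $M^\omega$.
\item\label{tL} {\rm(Longo \cite{L})} An infinite factor with separable predual, in standard form on $\Hs$ with conjugation $J$, has an amenable subfactor $P$ with $(P\cup JPJ)''=\B(\Hs)$.
\item\label{tM} {\rm(Marrakchi \cite[Theorem D]{Ma}; Haagerup \cite{H2})} Let $M$ be a {\rm III}$_1$ factor with separable predual which absorbs a Powers factor tensorially. Then the centralizer of some faithful normal state contains a hyperfinite {\rm II}$_1$ factor that is irreducible in $M$.
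\item\label{tH} {\rm(Haagerup \cite{H1})} For a normal linear map $\phi$ from $M$ to a Hilbert space, there are normal states $f,f'$ with $\|\phi(x)\|^2\leq\|\phi\|^2(f(x^*x)+f'(xx^*))$.
\item\label{tHM} {\rm(Haagerup--Musat \cite{HM})} Let $\beta$ be a bilinear form on a pair of $C^*$-algebras, with $\|[\beta(x_{ij},y_{kl})]\|\leq\kappa\|x\|\|y\|$ for all square matrices $x,y$. Then there are states $f_1,f_2,g_1,g_2$ with
\[
|\beta(x,y)|\leq\kappa\big(f_1(xx^*)^{1/2}g_1(y^*y)^{1/2}+f_2(x^*x)^{1/2}g_2(yy^*)^{1/2}\big).
\]
\end{enumerate}
\end{theorem}

In (\ref{tHM}) the states may be replaced by their normal parts when $\beta$ is a separately normal form on von Neumann algebras. To see this, compress each variable by a net of projections which tends strongly to $I$ and annihilates the singular parts.

We need two norm estimates from free probability. For free self-adjoint elements of trace zero, Voiculescu's inequality \cite{V} gives
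\begin{equation}\label{voic}
\Big\|\sum a_i\Big\|\leq\max\|a_i\|+2\Big(\sum\|a_i\|_2^2\Big)^{1/2}.
\end{equation}
If $D\geq0$ has trace $1$ and is free from a projection $e$, then
\begin{equation}\label{compress}
\|eDe\|\leq1+2\|D\|\tau(e)^{1/2}.
\end{equation}
Indeed, let $Q$ project onto the reduced words that begin with a letter from $W^*(D)$. Then $(I-Q)(D-I)(I-Q)=0$ and $QeQ=\tau(e)Q$.

\section{Commutators and small corners}\label{SCorner}

The main lemma of this section bounds a commutator by testing it in small corners. It is used for Theorem \ref{TB}, and again in Section \ref{SFin}. For a II$_1$ factor $M\subseteq\B(\Hs)$ and $\eta\in\Hs$, define $D_\eta\in L^1(M)$ by $\ip{x\eta}{\eta}=\tau(D_\eta x)$. Note that $D_{y\eta}=yD_\eta y^*$ for $y\in M$.

\begin{lemma}\label{local}
Let $M\subseteq\B(\Hs)$ be a {\rm II}$_1$ factor with separable predual, let $R\subseteq M$ be an irreducible hyperfinite subfactor, and let $T=T^*\in R'$. Suppose that, for some $t_0>0$,
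\begin{equation}\label{hyp}
|\ip{[T,x]\eta}{x\eta}|\leq\eps\|x\|^2\tau(e)
\end{equation}
whenever $e\in M$ is a projection with $\tau(e)\leq t_0$, $x\in eMe$ and $D_\eta\leq e$. Let $U\in M$ be a self-adjoint unitary of trace zero.
\begin{enumerate}[\rm(i)]
\item We have $\|[T,U]\|\leq9\eps$.
\item If also $\|[T,x]\|\leq\eps_0\|x\|$ for $x\in eMe$ whenever $e\in R$ and $\tau(e)\leq t_0$, then $\|[T,U]\|\leq\eps+4\eps_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to bound $\ip{(UTU-T)\eta}{\eta}$ for a unit vector $\eta$ with $D=D_\eta$ bounded. Pass to the GNS space of the state $\tau(D\,\cdot)$ of $M^\omega$, with cyclic vector again called $\eta$. Define $T$ there by
\[
\ip{Tx\eta}{y\eta}=\lim_\omega\ip{Tx_n\eta}{y_n\eta}.
\]
This operator commutes with $R^\omega$, and the hypotheses hold for $R^\omega\subseteq M^\omega$ and the vectors $y\eta$. Indeed, projections lift to projections of the same trace. If $yDy^*\leq e$, choose a lift with $y_n=e_ny_n$ and replace it by $f(y_nDy_n^*)y_n$, where $f(t)=\min(1,t^{-1/2})$.

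Take a diffuse abelian $A\subseteq R^\omega$ free from $M$. For $k\in\mathbb N$, choose orthogonal projections $p_1,\dots,p_k\in A$ of trace $1/k$, and a unitary $w\in A$ with $\tau(p_jw^n)=0$ for all $j$ and all $n\neq0$. For $z\in\mathbb T^k$ put
\[
r=\sum_jz_jp_jw,\qquad g=rU.
\]
Both are Haar unitaries free from $M$. We compare the positive and negative powers of $g$ in two ways.

\emph{Step 1.} Let $S_N=N^{-1}\sum_{n=1}^N(g^{-n}Tg^n-g^nTg^{-n})$. We claim that
\begin{equation}\label{step1}
\limsup_{N\to\infty}\,\sup_{k,z}\,|\ip{S_N\eta}{\eta}|\leq\eps.
\end{equation}
Let $e_1,\dots,e_L$ be the spectral projections of $g$ for $L\geq1/t_0$ equal arcs. We have $\|S_N\|\leq2\|T\|$ and $\|[S_N,g]\|\leq4\|T\|/N$, and the spectral measure of $g$ at $\eta$ is Haar measure. Approximating the arcs by trigonometric polynomials shows that $\ip{S_Ne_l\eta}{e_{l'}\eta}\to0$ for $l\neq l'$, uniformly in $k$ and $z$.

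Now apply (\ref{hyp}) to $x=g^{2n}e_l$ and a multiple of the vector $g^{-n}e_l\eta$. This gives $|\ip{S_Ne_l\eta}{e_l\eta}|\leq\eps\|e_lDe_l\|/L$. Sum over $l$, use (\ref{compress}), and let $L\to\infty$ to obtain (\ref{step1}).

\emph{Step 2.} Expand the unitary $W_n=(rU)^{n-1}r$ as $\sum_\alpha z^\alpha a_\alpha$, where $\alpha$ runs over the multisets of size $n$ in $\{1,\dots,k\}$. Let $p_\alpha\in A$ be the sum of the distinct $p_j$ with $j\in\alpha$. Then $a_\alpha=p_\alpha a_\alpha p_\alpha$ and $\tau(p_\alpha)\leq n/k$. We claim that
\begin{equation}\label{word}
\|a_\alpha\|\leq c_n\sqrt{(n-1)!}\;k^{-(n-1)/2},\qquad c_n=\sum_{s=0}^{n-1}\binom{n-1}{s}^{-1/2}.
\end{equation}
On $L^2(W^*(A,U))$, let $Q$ project onto the reduced words that begin with $U$, and put $\ell=QU$. Then $U=\ell+\ell^*$, and $\ell^*b\ell=\tau(b)\ell^*\ell$ for $b\in A$. The elements $b_j=\sqrt k\,p_jw$ are orthonormal and have trace zero. Hence
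\[
b_{j_1}Ub_{j_2}\cdots Ub_{j_n}=\sum_{s=1}^n(b_{j_1}\ell)\cdots(b_{j_{s-1}}\ell)\,b_{j_s}\,(\ell^*b_{j_{s+1}})\cdots(\ell^*b_{j_n}).
\]
Moreover the row $(b_j\ell)_j$ and the column $(\ell^*b_j)_j$ are contractions.

Fix $s$ and sum over the orderings of $\alpha$. The result is a product of a row contraction, a matrix over $A$, and a column contraction. The matrix has entry $b_j$ at $(\mu,\nu)$ when $(\mu,j,\nu)$ is an ordering of $\alpha$, and zero entries otherwise. On the support of $p_j$ it is $b_j$ times a matrix of zeros and ones, with at most $(n-s)!$ ones in each row and $(s-1)!$ in each column. So its norm is at most $\sqrt{k(s-1)!(n-s)!}$. Summing over $s$ and multiplying by $k^{-n/2}$ proves (\ref{word}).

There are $\binom{k+n-1}{n}$ multisets, so
\[
\limsup_{k\to\infty}\sum_\alpha\|a_\alpha\|^2\tau(p_\alpha)\leq c_n^2.
\]
Let $\zeta$ be $\eta$ or $U\eta$. Since $T$ commutes with $p_\alpha$,
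\[
\int\ip{[T,W_n]\zeta}{W_n\zeta}\,dz=\sum_\alpha\ip{[T,a_\alpha]p_\alpha\zeta}{a_\alpha p_\alpha\zeta}.
\]
By (\ref{hyp}) and (\ref{compress}), the absolute value of this integral has upper limit at most $\eps c_n^2$ as $k\to\infty$. In case (ii) we have instead
\[
\int\|[T,W_n]\zeta\|^2\,dz\leq\eps_0^2\sum_\alpha\|a_\alpha\|^2\tau(p_\alpha),
\]
so the upper limit is at most $\eps_0c_n$. The same bounds hold for $W_n^*$.

\emph{Step 3.} Since $g^n=W_nU$ and $g^{-n}=rW_{n+1}^*$,
\begin{align*}
\ip{(g^{-n}Tg^n-UTU)\eta}{\eta}&=\ip{[T,W_n]U\eta}{W_nU\eta},\\
\ip{(g^nTg^{-n}-T)\eta}{\eta}&=\ip{[T,W_{n+1}^*]\eta}{W_{n+1}^*\eta}.
\end{align*}
Subtract, integrate over $z$, and average over $n\leq N$. Let $k\to\infty$ and then $N\to\infty$. As $c_n\to2$, Steps 1 and 2 give the bounds $\eps+8\eps$ and $\eps+4\eps_0$.
\end{proof}

From now on we put
\[
K=4+2\sqrt2.
\]

\begin{proposition}\label{modcb}
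Let $M$ be a von Neumann algebra with separable predual. There is an amenable subalgebra $P\supseteq\Z(M)$ of $M$ such that, in every normal representation on a separable space,
\[
\|\ad(T)|_M\|_\cb\leq K\|\ad(T)|_M\|,\qquad T\in P'.
\]
\end{proposition}

\begin{proof}
On the properly infinite summand, let $P$ be generated by the center and a unital copy of $\B(\ell^2)$. The two norms are then equal. On the finite summand, take $P$ from Theorem \ref{tools} (\ref{tP1}). Both norms are essential suprema over the central decomposition, and finite type I fibers contribute zero. So we may assume that $M$ is a II$_1$ factor and that $P=R$ is an irreducible hyperfinite subfactor. Passing to $\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$ and scaling, we may also assume $T=T^*$ and $\|\ad(T)|_M\|=1$.

We recall the column estimate of \cite{SS1}. For a unit vector $\eta$, Theorem \ref{tools} (\ref{tH}) gives $\|[T,x]\eta\|^2\leq f(x^*x)+f'(xx^*)$. The left side is unchanged by $x\mapsto rx$ for $r\in\U(R)$. Averaging replaces $f'(xx^*)$ by $\tau(x^*x)$. Thus $\ad(T)$ has norm at most $\sqrt2$ on columns over $M$, and by taking adjoints also on rows.

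Apply Lemma \ref{local} to $\Mat_m(R)\subseteq\Mat_m(M)$ with $m$ even and $t_0=1/m$. A projection $e$ of trace at most $1/m$ equals $vv^*$ for a partial isometry $v$ supported in the first column. For $x=exe$, the factorization $x=v(v^*x)$ gives $\|[T,x]\|\leq2\sqrt2\|x\|$. If $e\in\Mat_m(R)$, we can take $v\in\Mat_m(R)$, and then $x=v(v^*xv)v^*$ gives $\|[T,x]\|\leq\|x\|$. So Lemma \ref{local} (ii) applies with $\eps=2\sqrt2$ and $\eps_0=1$. Take $U=\left(\begin{smallmatrix}0&V\\V^*&0\end{smallmatrix}\right)$ with $V$ a unitary matrix over $M$. We get $\|[T,V]\|\leq K$, and the Russo--Dye theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TB}]
By (\ref{arveson}) we must show that $\|\ad(T)|_M\|_\cb\leq(2+K)\|\ad(T)|_M\|$. Testing one matrix on one vector involves only a countably generated subalgebra and a separable subspace which reduces it and $T$. So we may assume that $\Hs$ is separable. Let $T_0$ be an average of $T$ over the algebra $P$ of Proposition \ref{modcb}. Both $\|T-T_0\|$ and $\|\ad(T_0)|_M\|$ are at most $\|\ad(T)|_M\|$, and the estimate follows.
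\end{proof}

\begin{lemma}\label{transfer}
\begin{enumerate}[\rm(i)]
\item\label{tr1} If $M\subseteq_\gamma N$, then $N'\subseteq_{9\gamma}M'$, and $M\vt Q\subseteq_{9\gamma}N\vt Q$ for every amenable $Q$.
\item\label{tr2} Let $M,N$ be $\gamma$-close, and let $P\subseteq M$ and $Q\subseteq M'$ be amenable. After conjugating $N$ by a unitary $I+O(\gamma)$, we have $P\subseteq N$ and $Q\subseteq N'$. If $P$ is irreducible in $M$, it is then irreducible in $N$, and likewise for $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{tr1}). For a contraction $y\in\Mat_n(N')$ we have $\|\ad(y)|_M\|\leq2\gamma$. Theorem \ref{TB} gives $\Mat_n(N')\subseteq_{9\gamma}\Mat_n(M')$. By (\ref{arveson}), $M\vt\B(\mathcal K)\subseteq_{9\gamma}N\vt\B(\mathcal K)$ for every $\mathcal K$; see \cite[Section 2]{CCSSWW}. Now average over $Q'$.

(\ref{tr2}). Use Theorem \ref{tools} (\ref{tC}) to arrange $P\subseteq N$, and then to arrange $Q\subseteq N'$. The second unitary lies in $(Q\cup N')''\subseteq P'$, so it preserves the first inclusion. Averaging over $P$ gives $P'\cap N\subseteq_{O(\gamma)}P'\cap M$, and Lemma \ref{reverse} with $\delta=0$ gives the last assertion.
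\end{proof}

\section{Approximate normalizers}\label{SNorm}

An operator whose commutator almost preserves $M$ is close to $M+M'$. This is the source of the constant in Theorem \ref{TA}.

\begin{proposition}\label{apriori}
Let $\Hs$ be separable, let $M\subseteq\B(\Hs)$ be a von Neumann algebra, and let $h\in\B(\Hs)$. If $\dist([h,x],M)\leq\delta\|x\|$ for all $x\in M$, then
\[
\dist(h,M+M')\leq(1+2K)\delta.
\]
\end{proposition}

\begin{proof}
Let $h_0$ be an average of $h$ over the algebra $P$ of Proposition \ref{modcb}. Then $\dist(h-h_0,M)\leq\delta$, and $h_0$ satisfies the same hypothesis as $h$. For a contraction $y\in\Mat_n(M')$, the operator $[h_0,y]$ commutes with $P$. Also $[[h_0,y],x]=[[h_0,x],y]$ has norm at most $2\delta\|x\|$ for $x\in M$. By Proposition \ref{modcb},
\begin{equation}\label{double}
\|[[h_0,x],y]\|\leq2K\delta
\end{equation}
for all contractions $x\in M\otimes\Mat_n\otimes I$ and $y\in M'\otimes I\otimes\Mat_n$.

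We show that (\ref{double}) implies $\dist(h_0,M+M')\leq2K\delta$. The inequality persists when $M$ is replaced by $M\vt\B(\ell^2)\otimes I$ and $h_0$ by $h_0\otimes I\otimes I$, and the conclusion can be recovered by a slice map. So assume that $M$ and $M'$ are properly infinite.

Suppose first that $M$ is a factor. It is then in standard form, and we take $P_1\subseteq M$ from Theorem \ref{tools} (\ref{tL}). By (\ref{arveson}) and (\ref{double}),
\[
\dist([h_0,x],M)\leq K\delta\|x\|,\qquad\dist([h_0,y],M')\leq K\delta\|y\|
\]
for $x\in M$ and $y\in M'$. An average $h_1$ of $h_0$ over $P_1$ has $\dist(h_0-h_1,M)\leq K\delta$, and it still satisfies the second inequality. An average $h_2$ of $h_1$ over $JP_1J$ therefore has $\dist(h_1-h_2,M')\leq K\delta$. Since $h_2$ commutes with $P_1$ and $JP_1J$, it is a scalar.

In general $h_0$ commutes with $\Z(M)$, and (\ref{double}) passes to almost every fiber of the central decomposition. The approximants just constructed are uniformly bounded. A measurable selection assembles them into elements of $M$ and $M'$.
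\end{proof}

\section{Finite factors in standard position}\label{SFin}

In this section $M$ is a II$_1$ factor with separable predual, acting on $L^2(M)$ with trace vector $\xi$, and $N$ is $\gamma$-close to $M$. Write $\rho(x)=Jx^*J$ for right multiplication by $x$. Fix an irreducible hyperfinite subfactor $R\subseteq M$. By Lemma \ref{transfer} we may assume that $R\subseteq N$ and $\rho(R)\subseteq N'$ are irreducible inclusions of II$_1$ factors, as in \cite[Section 4]{CCSSWW}. The vector state of $\xi$ on $N$ is invariant under conjugation by $\U(R)$, so it is the trace $\tau_N$.

We first lift unitaries from $M$ to $N$ so as to preserve the determinant of de la Harpe and Skandalis \cite{HS}.

\begin{lemma}\label{lift}
There is a map $u\mapsto\tilde u$ from $\U(M)$ to $\U(N)$, fixing $\U(R)$, such that $\tilde u=u+O(\gamma)$ and
\[
\tau_N\big((\widetilde{uv})^*\tilde u\tilde v\big)=1+O(\gamma^2),\qquad u,v\in\U(M).
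\]
\end{lemma}

\begin{proof}
Write $u=e^{ia}$ with $a=a^*\in W^*(u)$ and $\|a\|\leq\pi$. Choose a self-adjoint $b=a+O(\gamma)$ in $N$, taking $b=a$ if $u\in R$. Both traces are given by $\xi$, so after adding a scalar $O(\gamma)$ we have $\tau_N(b)=\tau_M(a)$. Put $\tilde u=e^{ib}$.

If $u_3=u_1u_2$, then $\tilde u_3^*\tilde u_1\tilde u_2=e^{ic}$ for a self-adjoint $c=O(\gamma)$ in $N$. It is enough to show that $\tau_N(c)=0$. Consider the loops
\[
f(t)=e^{-ita_3}e^{ita_1}e^{ita_2},\qquad g(t)=e^{-itb_3}e^{itb_1}e^{itb_2}e^{-itc},\qquad0\leq t\leq1,
\]
which are uniformly within $O(\gamma)$ of each other. Their winding numbers $\frac1{2\pi i}\int\tau_M(f^{-1}f')$ and $\frac1{2\pi i}\int\tau_N(g^{-1}g')$ differ by $\tau_N(c)/2\pi$.

By Bott periodicity, $f\oplus I$ is homotopic in some $\U(\Mat_n(M))$ to a loop $f_1(t)=e^{2\pi itp}e^{-2\pi itp'}$ with $p,p'$ projections. Every projection of $\Mat_n(M)$ is equivalent to one in $\Mat_n(R)$, so we may take $p,p'\in\Mat_n(R)$. Lemma \ref{transfer} (\ref{tr1}) and a partition of unity give a homotopy of loops in $\Mat_n(N)$ within $O(\gamma)$ of this one. It consists of invertibles, so $g\oplus I$ is homotopic to $f_1$ in $GL_n(N)$. The two traces agree on $R$. Hence the winding numbers are equal.
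\end{proof}

The next lemma produces the correction and verifies it on bounded vectors. The averaging device in its proof is the one behind the constancy of two-sided harmonic functions; compare \cite{W,DP}.

\begin{lemma}\label{unit}
After conjugating $N$ by a unitary $I+O(\gamma)$ that commutes with $R$ and $\rho(R)$, we have
\[
\ip{[x,y]\xi}{z\xi}=O(\gamma^2)
\]
for all contractions $x,z\in M$ and $y\in N'$.
\end{lemma}

\begin{proof}
Define $q(w)=\im\ip{\tilde w\xi}{w\xi}=O(\gamma)$ for $w\in\U(M)$. If $\zeta$ is a unit vector, $\zeta'=\zeta+O(\gamma)$ and $V=I+O(\gamma)$, then
\begin{equation}\label{add}
\im\ip{V\zeta'}{\zeta}=\im\ip{V\zeta}{\zeta}+\im\ip{\zeta'}{\zeta}+O(\gamma^2).
\end{equation}
With Lemma \ref{lift} this gives $\im\ip{\tilde u\tilde w\xi}{uw\xi}=q(uw)+O(\gamma^2)$. A second use of (\ref{add}) yields
\begin{equation}\label{left}
q(uw)-q(w)=\ip{\im(u^*\tilde u)w\xi}{w\xi}+O(\gamma^2).
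\end{equation}
Now let $v\in\U(M)$ and $y\in\U(N')$ satisfy $y=\rho(v)+O(\gamma)$. Put $c=\im\ip{(y-\tilde v)\xi}{v\xi}=O(\gamma)$. As $y$ commutes with $\tilde w$,
\[
\im\ip{y\tilde w\xi}{wv\xi}=\im\ip{\tilde w\tilde v\xi}{wv\xi}+\im\ip{(y-\tilde v)\xi}{\tilde w^*wv\xi}=q(wv)+c+O(\gamma^2).
\]
Applying (\ref{add}) to the left side gives
\begin{equation}\label{right}
q(wv)-q(w)=\ip{\im(\rho(v)^*y)w\xi}{w\xi}-c+O(\gamma^2).
\end{equation}
By (\ref{left}) and (\ref{right}), for $u,v\in\U(M)$ there is a self-adjoint operator $k_{u,v}=O(\gamma)$, independent of $w$, with
\begin{equation}\label{both}
q(uwv)-q(w)=\ip{k_{u,v}w\xi}{w\xi}+O(\gamma^2).
\end{equation}
When $u,v\in R$ we can take $k_{u,v}=0$.

Let $\mathcal F\subseteq\U(M)$ be finite. Choose $x_1,\dots,x_n\in\mathcal F$ and $j\in\{1,\dots,n\}$ uniformly and independently, and put $u=x_1\cdots x_{j-1}$ and $v=x_{j+1}\cdots x_n$. Fix $w\in\mathcal F$. The law of the tuple obtained by replacing $x_j$ with $w$ has density $|\mathcal F|\cdot\#\{i:x_i=w\}/n$ with respect to the uniform law. This density tends to $1$ in $L^1$, so
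\[
\mathbb E\,q(uwv)-\mathbb E\,q(x_1\cdots x_n)\longrightarrow0.
\]
Let $h$ be a weak$^*$ limit point of $\mathbb E\,q(x_1\cdots x_n)I-\mathbb E\,k_{u,v}$, first as $n\to\infty$ and then as $\mathcal F$ increases. Then $h=h^*=O(\gamma)$, and (\ref{both}) gives
\begin{equation}\label{quad}
q(w)=\ip{hw\xi}{w\xi}+O(\gamma^2),\qquad w\in\U(M).
\end{equation}
Since $q(uwv)=q(w)+O(\gamma^2)$ for $u,v\in\U(R)$, we may average $h$ over $R$ and $\rho(R)$.

Replace $N$ by $e^{-ih}Ne^{ih}$. A unitary in the new commutant has the form
\[
y_1=e^{-ih}ye^{ih}=\rho(v)(I+ik)+O(\gamma^2),\qquad k=\im(\rho(v)^*y)-\rho(v)^*h\rho(v)+h,
\]
with $y,v$ as above. By (\ref{right}) and (\ref{quad}), $\ip{kw\xi}{w\xi}=c+O(\gamma^2)$ for every $w\in\U(M)$. For $x\in\U(M)$, the operator $B=x^*y_1^*xy_1-I$ equals $i(k-x^*kx)+O(\gamma^2)$. Therefore
\begin{equation}\label{area}
\ip{Bw\xi}{w\xi}=O(\gamma^2),\qquad w\in\U(M).
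\end{equation}

To pass from unitaries to contractions, carry out the whole argument for $\Mat_2(M)$, $\Mat_2(N)$ and $\Mat_2(R)$ on $L^2(\Mat_2(M))$. The resulting $h$ commutes with both actions of $\Mat_2$, so it comes from an operator on $L^2(M)$. A contraction $z\in M$ is the $(1,1)$ entry of a unitary $w\in\Mat_2(M)$. Let $x$ act on the first row and $y_1$ on the first column, each acting as the identity elsewhere. Their group commutator differs from $I$ only on the $(1,1)$ entry, where the difference is $B$. So (\ref{area}) gives $\ip{Bz\xi}{z\xi}=O(\gamma^2)$, and polarization gives $\ip{B\xi}{z\xi}=O(\gamma^2)$.

Finally, $[x,y_1]=y_1xB$, $B=O(\gamma)$ and $x^*y_1^*z\xi=x^*zv^*\xi+O(\gamma)$. This proves the lemma for unitary $x$ and $y$. The Russo--Dye theorem extends it to contractions.
\end{proof}

We now assume that $N$ is in this position, and transfer the estimate to small corners.

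\begin{lemma}\label{small}
Let $p\in R$ be a projection of trace $1/m$, $m\in\mathbb N$. For contractions $x_1,x_2\in M$ and $y_1,y_2\in N'$,
\[
\ip{[x_1,y_1]p\xi}{x_2y_2p\xi}=O(\gamma^2/m).
\]
\end{lemma}

\begin{proof}
For $m=1$, approximate $y_2$ from $M'$ and use Lemma \ref{unit}, noting that $[x_1,y_1]=O(\gamma)$.

In general, take matrix units $(e_{ij})$ for a copy of $\Mat_m$ in $R$, with $e_{11}=p$. Put $a=x_1px_1^*+x_2px_2^*$. If $w\in R^\omega$ is a Haar unitary free from $M$, then the elements $w^iaw^{-i}$ are free, and (\ref{voic}) gives $\|\sum_{i=1}^mw^iaw^{-i}\|\leq8$. Passing to representing sequences, we find $r_1,\dots,r_m\in\U(R)$ and a projection $f\in M$, of trace as near $1$ as we wish, with $\|f(\sum_ir_iar_i^*)f\|\leq9$. Put $x_{j,i}=r_i^*fr_ix_j$. For $\lambda\in\mathbb T^m$ and $j=1,2$, the operator
\[
X_j=\sum_i\lambda_ir_ix_{j,i}e_{1i}
\]
has norm at most $3$. The same construction for $\rho(R)\subseteq N'$ gives unitaries $t_i\in\rho(R)$ and contractions $y_{j,i}\in N'$ such that $Y_j=\sum_it_iy_{j,i}\rho(e_{i1})$ has norm at most $3$.

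Now $R$ commutes with $N'$, $\rho(R)$ commutes with $M$, and $e_{1i}\rho(e_{l1})\xi=\delta_{il}p\xi$. Hence
\[
[X_1,Y_1]\xi=\sum_i\lambda_ir_it_i[x_{1,i},y_{1,i}]p\xi,\qquad X_2Y_2\xi=\sum_i\lambda_ir_it_ix_{2,i}y_{2,i}p\xi.
\]
Apply the case $m=1$ and integrate over $\lambda$ to obtain
\[
\sum_{i=1}^m\ip{[x_{1,i},y_{1,i}]p\xi}{x_{2,i}y_{2,i}p\xi}=O(\gamma^2).
\]
As the traces of the two cutoff projections tend to $1$, we have $x_{j,i}\to x_j$ and $y_{j,i}\to y_j$ strongly. The lemma follows.
\end{proof}

\begin{proposition}\label{finite}
If $M$ is a {\rm II}$_1$ factor with separable predual in standard position, and $N$ is $\gamma$-close to $M$, then $(M,N)$ has a correction.
\end{proposition}

\begin{proof}
Put $N$ in the position of Lemma \ref{unit}, and let $y\in N'$ be a self-adjoint contraction. We verify (\ref{hyp}) for $T=y$ with $\eps=O(\gamma^2)$.

Let $x\in eMe$ be a contraction and let $D_\eta\leq e$, so that $\eta=z\xi$ with $zz^*\leq e$. Choose $m$ with $1/(2m)<\tau(e)\leq1/m$, and $p$ as in Lemma \ref{small}. Then $z=x_1pv$ for a contraction $x_1\in M$ and a unitary $v\in M$. Approximating $\rho(v)$ by $y_1\in\U(N')$ gives $\eta=x_1y_1p\xi+O(\gamma m^{-1/2})$. As $[x,y]=O(\gamma)$,
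\[
\ip{[x,y]\eta}{x\eta}=\ip{[x,y]x_1y_1p\xi}{xx_1y_1p\xi}+O(\gamma^2/m).
\]
Substitute the identity
\[
[x,y]x_1y_1=[xx_1,yy_1]-y[xx_1,y_1]-x[x_1,yy_1]+xy[x_1,y_1],
\]
and move the outer factors to the other side of the inner product. Reordering elements of $M$ and $N'$ there costs $O(\gamma^2/m)$. Each of the four terms is then covered by Lemma \ref{small}, and (\ref{hyp}) follows.

By Lemma \ref{local}, $[y,U]=O(\gamma^2)$ for self-adjoint unitaries $U\in M$ of trace zero. The weak$^*$ closed convex hull of these contains every self-adjoint contraction of trace zero. Hence $[x,y]=O(\gamma^2)$ for all contractions $x\in M$ and $y\in N'$. Theorem \ref{TB}, applied to $N'$, gives $M\subseteq_{O(\gamma^2)}N$.
\end{proof}

\section{Reduction to finite factors}\label{SIII}

We reach a general factor through its core. For this we must arrange that the modular group of $M$ acts on $N$.

\begin{lemma}\label{modular}
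Let $M$ be a factor on a separable Hilbert space, with a cyclic and separating unit vector $\xi$. Suppose that the centralizer of its vector state contains a hyperfinite {\rm II}$_1$ factor $R$ that is irreducible in $M$. If $N$ is $\gamma$-close to $M$, then after conjugating $N$ by a unitary $I+O(\gamma)$, every $\Delta_M^{it}$ normalizes $N$.
\end{lemma}

\begin{proof}
Write $J=J_M$. By Lemma \ref{transfer} we may assume that $R\subseteq N$ and $JRJ\subseteq N'$ are irreducible. Since $r\xi=Jr^*J\xi$ for $r\in R$, the vector state of $\xi$ is invariant under conjugation by $\U(R)$ on $N$, and by $\U(JRJ)$ on $N'$. Its supports in $N$ and $N'$ are therefore $I$. So $\xi$ is cyclic and separating for $N$, the algebra $R$ lies in the centralizer, and $J_NrJ_N=JrJ$. In particular the hypotheses are now symmetric in $M$ and $N$, and both modular groups commute with $R$ and $JRJ$.

\emph{Step 1: the Tomita operators.} The form $\beta(x,y)=\ip{[x,y]\xi}{\xi}$ on $M\times N'$ is separately normal. By Lemma \ref{transfer} (\ref{tr1}), it satisfies Theorem \ref{tools} (\ref{tHM}) with $\kappa=O(\gamma)$. It is invariant under simultaneous conjugation of $x$ by $r\in\U(R)$ and of $y$ by $JrJ$. Average the resulting inequality over the unitary groups of increasing matrix algebras that generate $R$, using the Cauchy--Schwarz inequality. By irreducibility, the averaged normal functionals converge pointwise to multiples of the vector state. Hence
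\[
|\beta(x,y)|\leq\kappa\big(\|x^*\xi\|\|y\xi\|+\|x\xi\|\|y^*\xi\|\big).
\]
The two products on the right define two projective norms on the algebraic tensor product $M\odot N'$. For a given tensor, shortest representations attaining these norms differ by an invertible matrix. Its singular value decomposition gives one representation attaining both. So $\beta$ is dominated by $\kappa$ times the sum of the two norms. By Hahn--Banach, it is a sum of two forms, each dominated by $\kappa$ times one of the products.

Since $\beta(x,y)=\ip{y\xi}{x^*\xi}-\ip{x\xi}{y^*\xi}$, we obtain operators $X,Y=I+O(\gamma)$ with
\begin{equation}\label{XY}
\ip{Xx\xi}{y^*\xi}=\ip{y\xi}{Yx^*\xi},\qquad x\in M,\ y\in N'.
\end{equation}
This identity is preserved on conjugating $X$ by $r_1Jr_2J$ and $Y$ by $r_2Jr_1J$, for $r_1,r_2\in\U(R)$. After averaging, $X$ commutes with $R$ and $JRJ$. The $R$-central vectors are the multiples of $\xi$, so $X\xi\in\C\xi$. Equation (\ref{XY}) says that $S_NX\supseteq YS_M$ for the Tomita operators, that is,
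\[
\Delta_N^{1/2}X\supseteq J_NYJ\,\Delta_M^{1/2}.
\]

\emph{Step 2: an analytic family.} Apply the three lines theorem to vectors of compact spectral support for $\log\Delta_M$. It shows that $F(z)=\Delta_N^zX\Delta_M^{-z}$ defines operators of norm at most $1+O(\gamma)$ on the strip $0\leq\operatorname{Re}z\leq1/2$. This function is strongly continuous on the strip and analytic inside it, with
\[
F(it)=\Delta_N^{it}X\Delta_M^{-it},\qquad F(\tfrac12+it)=\Delta_N^{it}J_NYJ\Delta_M^{-it}.
\]
Interchanging $M$ and $N$ gives a second such function $G$. On the boundary, and hence everywhere, $FG$ and $GF$ are $I+O(\gamma)$. So $F(z)^{-1}$ exists, is uniformly bounded, and has the same regularity as $F$.

For $z$ on the boundary, conjugation by $F(z)$ carries contractions of $M$ to within $O(\gamma)$ of $N$, and contractions of $M'$ to within $O(\gamma)$ of $N'$. The three lines theorem in each variable now gives
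\[
[F(w)xF(w)^{-1},F(z)yF(z)^{-1}]=O(\gamma)
\]
for all $z,w$ in the strip and all contractions $x\in M$, $y\in M'$.

\emph{Step 3: continuity.} Put $h=F(z)^{-1}F(w)-I$. This operator commutes with $R$ and $JRJ$, and $h\xi=0$. If $\|h\|\leq1/2$, Step 2 gives $[[h,x],y]=O(\gamma+\|h\|^2)$. By Theorem \ref{TB} and Proposition \ref{apriori}, $h$ lies within $O(\gamma+\|h\|^2)$ of $M+M'$. Averaging over $R$ and $JRJ$ puts it equally near a scalar. As $h\xi=0$, we get $\|h\|\leq C(\gamma+\|h\|^2)$ for an absolute $C\geq1$.

Thus $\|h\|\leq2C\gamma$ or $\|h\|\geq1/(2C)$. In the open strip $h$ is norm continuous in $(z,w)$ and vanishes when $z=w$, so the first alternative always holds there. By strong continuity it also holds on the boundary. Taking $z=0$ and $w=it$ gives
\[
\Delta_N^{it}\Delta_M^{-it}=I+O(\gamma),\qquad t\in\mathbb R.
\]
Average over $t$ with an invariant mean, and take the unitary part $V=I+O(\gamma)$ of the result. Then $V\Delta_M^{it}V^*=\Delta_N^{it}$, so $\Delta_M^{it}$ normalizes $V^*NV$.
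\end{proof}

\begin{proposition}\label{factor}
If $M$ is a factor on a separable Hilbert space $\Hs$ and $N$ is $\gamma$-close to $M$, then $(M,N)$ has a correction.
\end{proposition}

\begin{proof}
Let $R_\infty$ be the amenable III$_1$ factor. By Lemma \ref{transfer}, $M\vt R_\infty$ and $N\vt R_\infty$ are $9\gamma$-close. Slicing a correction for this pair by a normal state gives one for $(M,N)$. So we may assume that $M$ is of type III$_1$ and absorbs a Powers factor. It is then in standard form. By Theorem \ref{tools} (\ref{tM}) and Lemma \ref{modular}, we may assume that a modular group $\Delta^{it}$ of $M$ normalizes $N$.

Form the crossed products $\widehat M$ and $\widehat N$ by this action on $\Hs\otimes L^2(\mathbb R)$. They are the fixed point algebras of $M\vt\B(L^2(\mathbb R))$ and $N\vt\B(L^2(\mathbb R))$ under conjugation by the same unitaries $\Delta^{it}\otimes\lambda_{-t}$. Averaging shows that they are $9\gamma$-close.

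The core $\widehat M$ is a II$_\infty$ factor in standard form. So it is $M_0\vt\B(\ell^2)\otimes I$ on $L^2(M_0)\otimes\ell^2\otimes\ell^2$, for a II$_1$ factor $M_0$. By Lemma \ref{transfer} (\ref{tr2}), a conjugate of $\widehat N$ by a unitary $I+O(\gamma)$ has the form $N_0\vt\B(\ell^2)\otimes I$. Slicing shows that $N_0$ is $O(\gamma)$-close to $M_0$. Proposition \ref{finite} and Lemma \ref{transfer} (\ref{tr1}) now give a correction $\hat h$ for $(\widehat M,\widehat N)$.

Conjugate everything by the unitary $\zeta(s)\mapsto\Delta^{is}\zeta(s)$ of $L^2(\mathbb R,\Hs)$. The canonical copies of $M$ and $N$ become $M\otimes I$ and $N\otimes I$, and both dual actions are implemented by characters acting on $L^2(\mathbb R)$. Average over these with an invariant mean, and then slice by a normal state. This defines a unital completely positive $\B(\Hs)$-bimodule map $\Psi$ into $\B(\Hs)$ with $\Psi(\widehat N)\subseteq N$. Then $\Psi(\hat h)$ is a correction for $(M,N)$.
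\end{proof}

\section{Lipschitz stability}\label{SMain}

We now remove the remaining hypotheses, reduce the norm of the correction, and iterate.

\begin{proposition}\label{general}
Every $\gamma$-close pair $(M,N)$ has a correction $h$ with
\[
\|h\|\leq(9+4\sqrt2)\gamma+O(\gamma^2).
\]
\end{proposition}

\begin{proof}
Suppose first that $\Hs$ is separable. To find some correction, we may assume by Lemma \ref{transfer} (\ref{tr2}) that $\Z(M)\subseteq N\cap N'$. Decompose both algebras over $\Z(M)$. Approximating countable weak$^*$ dense subsets of the unit balls shows that almost all fibers $M_s,N_s$ are $O(\gamma)$-close. The $M_s$ are factors. Proposition \ref{factor} gives skew-adjoint operators $h_s=O(\gamma)$ with
\[
[x+[h_s,x],y]=O(\gamma^2)
\]
for contractions $x\in M_s$ and $y\in N_s'$. This can be expressed by countably many measurable, weakly closed conditions on $h_s$, so $h_s$ can be selected measurably. Its direct integral satisfies the same estimate for $M$ and $N'$, and is a correction by Theorem \ref{TB}.

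Now let $h$ be any correction for the original pair. For a contraction $x\in M$, the operator $x+[h,x]$ is within $O(\gamma^2)$ of an element of $N$ of norm at most $1+O(\gamma)$. Hence $\dist([h,x],M)\leq\gamma+O(\gamma^2)$. By Proposition \ref{apriori},
\[
h=a+a'+h_1,\qquad a\in M,\quad a'\in M',\quad\|h_1\|\leq(1+2K)\gamma+O(\gamma^2),
\]
and all three terms may be taken skew-adjoint. The operator $[h-h_1,x]=[a,x]$ lies in $M$ and has norm $O(\gamma)$, so it is within $O(\gamma^2)$ of $N$. Thus $h_1$ is also a correction, and $1+2K=9+4\sqrt2$.

For general $\Hs$, fix a finite set $\mathcal F$ of contractions in $M$ and a finite set of vectors. Choosing approximants alternately gives $(\gamma+\gamma^2)$-close separable unital $C^*$-subalgebras of $M$ and $N$, the first containing $\mathcal F$. Some separable subspace $\Hs_0$ contains the given vectors and reduces both algebras. By Kaplansky's theorem, their restrictions generate $(\gamma+\gamma^2)$-close von Neumann algebras on $\Hs_0$. Take a correction $h_0$ for these with the stated norm bound, and extend it by zero. For each $x\in\mathcal F$ there is $n_x\in N$ with $\|n_x\|\leq2$ and
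\[
(x+[h_0,x]-n_x)|_{\Hs_0}=O(\gamma^2).
\]
Take weak$^*$ limits of $h_0$ and the $n_x$ along a cofinal ultrafilter on these finite sets. The limit of $h_0$ satisfies (\ref{correq}) and the norm bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TA}]
Put $\gamma=d(M,N)$ and let $u_1=e^h$, with $h$ from Proposition \ref{general}. Then $u_1Mu_1^*\subseteq_{O(\gamma^2)}N$. By Lemma \ref{reverse}, $u_1Mu_1^*$ and $N$ are $C\gamma^2$-close for an absolute constant $C$.

Repeat the construction. If $\gamma_0$ is small enough, the successive distances decrease at least geometrically. We obtain unitaries $u_2,u_3,\dots$ with $\sum_{n\geq2}\|u_n-I\|=O(\gamma^2)$. The products $u_n\cdots u_1$ converge in norm to a unitary $u$ with $uMu^*=N$, and
\[
\|u-I\|\leq(9+4\sqrt2)\gamma+O(\gamma^2).
\]
Since $9+4\sqrt2<14.7$, this is at most $15\gamma$ once $\gamma_0$ is small enough.
\end{proof}

\begin{question}
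What is the least $C$ such that $\|u-I\|\leq(C+o(1))d(M,N)$ can always be achieved as $d(M,N)\to0$? We have shown that $1/2\leq C\leq9+4\sqrt2$.
\end{question}

\section{Failure of stronger forms of stability}\label{SEx}

Let $\Gamma$ be the free group on generators $s_1,s_2,\dots$, with left and right regular representations $\lambda$ and $\rho$. Pytlik and Szwarc \cite{PS} construct an analytic family of representations $\pi_z$ of $\Gamma$ on $\ell^2\Gamma$, for $|z|<1$. They satisfy $\sup_g\|\pi_z(g)\|\leq2|1-z^2|/(1-|z|)$, they are unitary for real $z$, and
\[
\pi_0=\lambda,\qquad\ip{\pi_z(s_i)\delta_e}{\delta_e}=z.
\]
By Cauchy's estimate, $\sup_g\|\pi_s(g)-\pi_t(g)\|=O(|s-t|)$ for $s,t\in[0,1/2]$; compare \cite{BOT}.

Put $B=C^*_r(\Gamma)$ and $E=\mathcal K(\ell^2\Gamma)\otimes B$, and let $\mathcal M(E)$ be the multiplier algebra of $E$. With $V_t=\sum_g\pi_t(g)\otimes e_{gg}$, define $\sigma_t(b)=V_t(I\otimes b)V_t^*$ for $b\in B$. Then $\sigma_t(\lambda(g))=\pi_t(g)\otimes\lambda(g)$. So $\sigma_t$ embeds $B$ in $\mathcal M(E)$, and $\|\sigma_s-\sigma_t\|=O(|s-t|)$. The unitary $V=\sum_ge_{gg}\otimes\lambda(g)\in\mathcal M(E)$ satisfies
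\begin{equation}\label{fell}
\sigma_0(b)=V(b\otimes I)V^*.
\end{equation}
The unitaries $v_i=I\otimes\rho(s_i)$ commute with $E$. As in \cite{OA3}, we use the estimates
\begin{equation}\label{test}
\Big\|\sum_{i=1}^n\sigma_t(\lambda(s_i))v_i\Big\|\geq tn,\qquad\Big\|\sum_{i=1}^n\lambda(s_i)\otimes v_i\Big\|_{\min}\leq2\sqrt n.
\end{equation}
The first is seen on $\delta_e\otimes\delta_e$. The second follows from Fell absorption and the standard bound $\|\sum_{i\leq n}\lambda(s_i)\|\leq2\sqrt n$.

The first part of Theorem \ref{TC} is a perturbation counterpart of Pisier's example \cite{Pi} of a completely bounded homomorphism that cannot be made $^*$-preserving by a similarity in its target von Neumann algebra.

\begin{proof}[Proof of Theorem \ref{TC} (\ref{TC1})]
Let $M=\sigma_0(B)''$ and $N=\sigma_t(B)''$ with $t>0$. These are II$_1$ factors, and $d(M,N)\leq2\|V_t-V_0\|=O(t)$. Suppose that $uMu^*=N$ for a unitary $u\in(M\cup N)''$. Both $u$ and $V$ commute with every $v_i$. By (\ref{fell}), conjugation by $V^*u^*$ carries $N$ into $\B(\ell^2\Gamma)\otimes I$ and fixes the $v_i$. So the two norms in (\ref{test}) are equal, which is impossible for $n>4/t^2$.
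\end{proof}

For the second part we turn (\ref{test}) into a numerical invariant. Given a unital $^*$-homomorphism $\sigma:B\to\mathcal M(E)$ and $\delta>0$, put
\[
\nu_\delta(\sigma)=\sup\frac1n\Big\|\sum_{i=1}^n\theta(\sigma(u_i))w_i\Big\|,\qquad\nu(\sigma)=\inf_{\delta>0}\nu_\delta(\sigma).
\]
The supremum is over all $n$, all nondegenerate representations $\theta$ of $E$ (extended to multipliers), and all unitaries $u_i\in B$ and $w_i\in\theta(E)'$ with $\|\sum u_i\otimes w_i\|_{\min}\leq\delta n$.

\begin{lemma}\label{nu}
\begin{enumerate}[\rm(i)]
\item\label{nu1} The function $t\mapsto\nu(\sigma_t)$ is continuous, $\nu(\sigma_0)=0$, and $\nu(\sigma_t)\geq t$.
\item\label{nu2} Let $\alpha_j$ be automorphisms of $E$ and let $\beta$ be an automorphism of $B$. If $\alpha_j\circ\sigma\to\sigma'\circ\beta$ pointwise in norm, then $\nu(\sigma')\leq\nu(\sigma)$.
\end{enumerate}
\end{lemma}

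\begin{proof}
Each $\nu_\delta$ is unchanged on composing $\sigma$ with automorphisms of $E$ or $B$. It is also lower semicontinuous for pointwise norm convergence, being a supremum of continuous functions. This proves (\ref{nu2}).

Continuity follows from $|\nu(\sigma)-\nu(\sigma')|\leq\|\sigma-\sigma'\|$, and the lower bound from (\ref{test}). By (\ref{fell}), $\nu(\sigma_0)$ may be computed using $b\mapsto b\otimes I$. The operators $\theta(b\otimes I)$ lie in the type I factor $\theta(\mathcal K(\ell^2\Gamma)\otimes I)''$, which commutes with $\theta(E)'$. So the norm in the definition of $\nu_\delta$ is the minimal one, and $\nu_\delta(\sigma_0)\leq\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TC} (\ref{TC2})]
Let $A_t$ consist of the sequences $(x_j+\sigma_t(b))_{j\geq1}$ with $(x_j)\in c_0(\mathbb N,E)$ and $b\in B$. It acts diagonally on $\ell^2(\mathbb N)\otimes\ell^2\Gamma\otimes\ell^2\Gamma$. This is a unital separable $C^*$-algebra. It is exact, being a split extension of the exact algebra $B$ by the exact algebra $c_0(\mathbb N,E)$. The norm of such a sequence is at least $\|b\|$, so $d(A_s,A_t)=O(|s-t|)$.

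The algebra $E$ is simple \cite{Po}, and $c_0(\mathbb N,E)$ is an essential ideal of $A_t$. Hence the minimal nonzero closed ideals of $A_t$ are the coordinate copies of $E$. An isomorphism $\Phi:A_s\to A_t$ therefore carries the $j$th copy onto the $j'$th copy by an automorphism $\alpha_j$ of $E$, where $j\mapsto j'$ is a permutation. It also induces an automorphism $\beta$ of the quotient $B$.

Apply $\Phi$ to the constant sequence $\sigma_s(b)$. The $j'$th coordinate of the image is $\alpha_j(\sigma_s(b))$, and these coordinates converge in norm to $\sigma_t(\beta(b))$. By Lemma \ref{nu} (\ref{nu2}) and symmetry, $\nu(\sigma_s)=\nu(\sigma_t)$.

Choose $t_1>0$ so small that the $A_t$ with $0\leq t\leq t_1$ are at mutual distances less than $\eps$. By Lemma \ref{nu} (\ref{nu1}), $\nu(\sigma_t)$ takes every value in $[0,t_1]$ on this interval. So these algebras represent a continuum of isomorphism classes.
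\end{proof}

\begin{question}
Are sufficiently close \emph{simple} separable $C^*$-algebras isomorphic?
\end{question}

\end{document}
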